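\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools,enumitem,hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\FB}{\mathfrak{B}}
\newcommand{\pd}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mb}{\mathbf}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\bPi}{\boldsymbol{\Pi}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Stability and instability of ODE blowup at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the regularity at which the ODE blowup of the focusing wave equation is stable without symmetry assumptions, for conformal and superconformal powers $p$ in dimensions $d\geq2$. Asymptotic stability holds in the scaling critical Besov space $B^{s_c}_{2,1}\times B^{s_c-1}_{2,1}$, hence in every Sobolev space above scaling. In $H^{s_c}\times H^{s_c-1}$ it holds outside an exponentially small set of blowup points, but it fails at a prescribed point: arbitrarily small perturbations can steer the Lorentz parameter of the profile along a given curve. We assume that $p$ is odd or $s_c<p+\frac12$, which is automatic for $d\leq8$, and we show that some condition of this kind is necessary.
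\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We study real-valued solutions of
\begin{equation}\label{NLW}
\Box\psi=F(\psi),\qquad \Box=\pd_t^2-\Delta_x,\qquad F(z)=z|z|^{p-1},
\end{equation}
on $\RR^{1,d}$. Put $s_p=\frac2{p-1}$ and $s_c=\frac d2-s_p$. The rescaling $\psi\mapsto\lambda^{s_p}\psi(\lambda\,\cdot)$ preserves the equation and the $\dot H^{s_c}\times\dot H^{s_c-1}$ norm of the data $\psi[0]=(\psi(0),\pd_t\psi(0))$. For $p\geq1+\frac4{d-1}$, that is $s_c\geq\frac12$, this is the natural threshold of the local theory \cite{LS}. The simplest singular solutions are the ODE blowup and its Lorentz boosts,
\[
\psi^*_{\beta,T}(t,x)=c_p\gamma(\beta)^{-s_p}(T-t+\beta\cdot x)^{-s_p},\qquad |\beta|<1,
\]
where $c_p^{p-1}=s_p(s_p+1)$ and $\gamma(\beta)=(1-|\beta|^2)^{-1/2}$.

F.~Merle and H.~Zaag proved stability of this family in the energy space for $d=1$ and for subconformal powers \cite{MZ07,MZ15,MZ16}. R.~Donninger and B.~Sch\"orkhuber treated non-radial perturbations in $H^2\times H^1$ for $d=3$ and $p>3$ \cite{DS}. M.~Ostermann \cite{O} then proved asymptotic stability of $\psi^*_{0,1}$ for all $d$ and $p$, under smooth perturbations that are small in $H^k\times H^{k-1}$ with an integer $k>\frac d2$. J.~Liu \cite{Liu} extended this to all $|\beta|<1$. At the critical regularity, stability is known for radial data: for the energy-critical power in dimensions $3\leq d\leq6$ by work of R.~Donninger, Z.~Rao and D.~Wallauch \cite{D,DR,W1}, and for $p=5$, $d\geq3$, by work of D.~Wallauch \cite{W2}.

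It is natural to ask whether the theorem of \cite{O} holds all the way down to $H^{s_c}\times H^{s_c-1}$. We show that it holds in every Sobolev space above this one, and in a critical Besov space. In $H^{s_c}\times H^{s_c-1}$ itself it is false, and it becomes true again if the blowup point may be moved.

\subsection{Statement of the results}
We assume throughout that
\begin{equation}\label{H}
d\geq2,\qquad p\geq1+\tfrac4{d-1},\qquad\text{and}\qquad s_c<p+\tfrac12\ \text{ or }\ p\text{ is an odd integer}.
\end{equation}
The last condition is automatic if $d\leq8$ or $s_c\leq\frac32$. In particular, it holds for the energy-critical equation in every dimension. We write
\[
\FB^s_\rho=B^s_{2,\rho}\times B^{s-1}_{2,\rho},\qquad \HH^s=\FB^s_2=H^s\times H^{s-1},\qquad q=\tfrac{(d+1)(p-1)}2 .
\]
For $R\geq1$ consider the cone $\Omega_R(T,x_0)=\{0\leq t<T,\ |x-x_0|<R(T-t)\}$. A \emph{solution} in this cone is a function that belongs to $L^q$ on each truncation $\{t<t_1\}$, $t_1<T$, and satisfies Duhamel's formula there. Solutions are unique by Lemma~\ref{Unique}. To a function $\psi$ we associate the \emph{rescaled pair}
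\begin{equation}\label{Rescaled}
\bpsi(\tau)(\xi)=\big(\lambda^{s_p}\psi,\ \lambda^{s_p+1}\pd_t\psi\big)(T-\lambda,\,x_0+\lambda\xi),\qquad\lambda=Te^{-\tau}.
\end{equation}
For $\psi^*_{\beta,T}$ and $x_0=0$ this pair is constant in $\tau$ and equals $\mb f_\beta:=\psi^*_{\beta,1}[0]$. In the three theorems below we fix $R\geq1$ and $|\beta_0|<1/R$, and we prescribe
\begin{equation}\label{Data}
\psi[0]=\mb f_{\beta_0}+\mb f
\end{equation}
on the base of the cone. Constants may depend on $d,p,R,\beta_0$.

\begin{theorem}\label{ThmBesov}
There are $\delta,\eta>0$ with the following property. If $\|\mb f\|_{\FB^{s_c}_1(\RR^d)}\leq\delta$, then there are $T^*,\beta^*$ and a unique solution of \eqref{NLW}, \eqref{Data} in $\Omega_R(T^*,0)$ such that
\[
|T^*-1|+|\beta^*-\beta_0|+\sup_{\tau\geq0}\|\bpsi(\tau)-\mb f_{\beta^*}\|_{\FB^{s_c}_1(\BB_R)}\lesssim\|\mb f\|_{\FB^{s_c}_1}
\]
and $\bpsi(\tau)\to\mb f_{\beta^*}$ in $\FB^{s_c}_1(\BB_R)$ as $\tau\to\infty$. If moreover $\mb f\in\HH^s(\RR^d)$ with $s_c<s<s_c+\eta$, then
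\[
\|\bpsi(\tau)-\mb f_{\beta^*}\|_{\HH^s(\BB_R)}\lesssim_s e^{-(s-s_c)\tau}\|\mb f\|_{\HH^s}.
\]
\end{theorem}

\begin{theorem}\label{ThmSobolev}
There are $\delta,\varepsilon_0,C>0$ and a cube $Q_0$ centred at $0$ such that the following holds whenever $0<\|\mb f\|_{\HH^{s_c}(\RR^d)}\leq\delta$.
\begin{enumerate}[label=(\alph*)]
\item For $0<\varepsilon\leq\varepsilon_0$ there is a set $Z\subset Q_0$ of measure
\[
|Z|\leq C\exp\big(-\varepsilon^2/(C\|\mb f\|_{\HH^{s_c}}^2)\big)
\]
such that for every $x_0\in Q_0\setminus Z$ there are $T^*,\beta^*$ and a unique solution of \eqref{NLW}, \eqref{Data} in $\Omega_R(T^*,x_0)$ with
\[
|T^*-1-\beta_0\cdot x_0|+|\beta^*-\beta_0|+\sup_{\tau\geq0}\|\bpsi(\tau)-\mb f_{\beta^*}\|_{\HH^{s_c}(\BB_R)}\leq\varepsilon
\]
and $\bpsi(\tau)\to\mb f_{\beta^*}$ in $\HH^{s_c}(\BB_R)$.
\item If $\beta_0=0$ and $\mb f$ is even, the same conclusion holds for $x_0=0$, with $\beta^*=0$ and $\varepsilon=C\|\mb f\|_{\HH^{s_c}}$.
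\end{enumerate}
\end{theorem}

\begin{theorem}\label{ThmDrift}
Let $\rho>1$ and $\varepsilon>0$. Each of the following occurs for some $\mb f$ with $\|\mb f\|_{\FB^{s_c}_\rho(\RR^d)}<\varepsilon$, some $T$ with $|T-1|<\varepsilon$, and the solution of \eqref{NLW}, \eqref{Data} in $\Omega_R(T,0)$.
\begin{enumerate}[label=(\alph*)]
\item Given any $|\beta'|<1/R$: $\mb f$ is a Schwartz function, and $\bpsi(\tau)\to\mb f_{\beta^*}$ in $\HH^{s_c}(\BB_R)$ for some $\beta^*$ with $|\beta^*-\beta'|<\varepsilon$.
\item Given any Lipschitz curve $\Gamma$ on $[0,\infty)$ with $\Gamma(0)=\beta_0$ and $\sup|\Gamma|<1/R$: there is a homeomorphism $\varsigma$ of $[0,\infty)$ such that $\|\bpsi(\tau)-\mb f_{\Gamma(\varsigma(\tau))}\|_{\HH^{s_c}(\BB_R)}\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
No other vertex on the axis $x=0$ restores stability in Theorem~\ref{ThmDrift}. Indeed, the $L^q$ norm is scale invariant, so $\psi\notin L^q(\Omega_R(T,0))$, and no solution exists in a cone with a later vertex. In a cone with an earlier vertex $\psi$ belongs to $L^q$, so its rescaling cannot stay near a profile. Hence stability on a prescribed axis holds for perturbations in $\HH^s$ if and only if $s>s_c$, and in $\FB^{s_c}_\rho$, $\rho\geq1$, if and only if $\rho=1$.
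\end{remark}

\begin{remark}
For $d=3$ and $p=5$, the results of \cite{DS,O,Liu} require smallness in $H^2\times H^1$. Theorem~\ref{ThmBesov} requires it only in $B^1_{2,1}\times B^0_{2,1}$. Theorem~\ref{ThmDrift} shows that the radial energy space theorem of \cite{D} does not extend to non-radial data with the vertex kept on the axis. By part (b), $\bpsi(\tau)$ may even accumulate at every $\mb f_\beta$ with $\beta$ in a given compact ball.
\end{remark}

\begin{remark}
The last condition in \eqref{H} cannot be dropped. Appendix~\ref{App} shows that the solution can leave $H^{s_c}$ after an arbitrarily short time if $p$ is not odd and $s_c\geq p+\frac32$. We do not settle the window $p+\frac12\leq s_c<p+\frac32$, which occurs only for $d\geq9$. We also do not treat $d=1$ or subconformal powers, and our exponent $\eta$ is smaller than the rate obtained in \cite{O} for regular data.
\end{remark}

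\subsection{Related work}
At high regularity, I.~Kadar and W.~Li \cite{KL} proved that entire ODE blowup surfaces are stable and remain regular. For subconformal powers, the Lorentz parameter was identified with the slope of the blowup surface in \cite{MZ15}. B.~Bringmann \cite{B} treated random radial perturbations below the energy space. Upper bounds on the blowup rate for solutions that stay near the family with a time-dependent parameter are given in \cite{K}.

Several of our tools are taken from elsewhere. The semigroup framework is that of \cite{DS,O}. Passing to the rest frame of the profile goes back to \cite{MZ07,MZ16} and was applied to the spectral problem in \cite{Liu}. Classifying modes through polynomial solutions is familiar from de Sitter space \cite{HX}. The Strichartz exponents are those of \cite{LS}, frequency envelopes are due to T.~Tao \cite{T}, and Lemma~\ref{Chain} is a variant of the chain rules in \cite{NO}. Subgaussian bounds for dyadic martingales are a classical tool, see \cite{CWW}.

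\subsection{Outline of the proof}
Heuristically, a perturbation in $\HH^{s_c}$ displaces the blowup surface by a function in $H^{d/2+1}$. Its slope, the Lorentz parameter, lies in $H^{d/2}$, which does not embed into $L^\infty$, whereas $B^{d/2}_{2,1}$ does. To turn this into a proof we write $\psi=\psi^*_{\beta,T}+\phi+w$, with $\beta$ piecewise constant in time.
\begin{itemize}
\item \emph{The free part.} The function $w$ lives on all of $\RR^d$. It carries the rough data and all nonlinear terms, and is controlled by Strichartz estimates without potential.
\item \emph{The linearized part.} The function $\phi$ lives in the cone and solves the linearized equation with the potential times $w$ as source. It gains half a derivative over scaling, which gives a spectral gap. We also construct free waves that focus at the vertex and change $\beta$ by a prescribed amount.
\item \emph{The nonlinear part.} One application of the Schauder--Tychonoff theorem produces $w$, $\phi$, $T$ and $\beta$. The change of $\beta$ at the $j$-th dyadic scale is bounded by the size $\alpha_j$ of the data at frequency $2^j$. If $\alpha\in\ell^1$, then $\beta$ converges. If $\alpha\in\ell^2$, it behaves like a convergent martingale in the blowup point. If $\alpha\notin\ell^1$, it can be steered.
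\end{itemize}

\subsection{Notation}
$\BB_R$ is the open ball of radius $R$ about $0$ in $\RR^d$. Spaces on $\BB_R$ consist of restrictions and carry the quotient norm. We denote by $P_j$, $j\geq0$, the inhomogeneous Littlewood--Paley operators and put
\[
\|\mb f\|_{(j)}=2^{js_c}\|P_jf_1\|_2+2^{j(s_c-1)}\|P_jf_2\|_2 .
\]
Boldface letters denote pairs, and $f_\beta$ is the first component of $\mb f_\beta$. Unless stated otherwise, \eqref{Rescaled} is taken at the vertex $(1,0)$, so that $\lambda=1-t=e^{-\tau}$. We fix a closed ball $K\subset\BB_{1/R}$ centred at $0$ with $\beta_0$ in its interior, and allow constants to depend on $K$. Finally,
\[
m=\tfrac{d+1}2,\qquad\omega_0=\min\{s_p,\tfrac12\},\qquad\HH=\HH^{s_c+1/2}(\BB_R).
\]
Note that $q=m(p-1)=(d+1)/s_p>p$.

\section{The free wave evolution}
\subsection{Strichartz estimates}
Call $(a,b)$ admissible if $2<a\leq\infty$, $2\leq b<\infty$ and $\frac1a+\frac{d-1}{2b}\leq\frac{d-1}4$, and put $s(a,b)=\frac d2-\frac db-\frac1a$. For admissible pairs $(a,b)$ and $(\tilde a,\tilde b)$, the Strichartz estimates \cite{KT} on $[0,1]\times\RR^d$ read
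\[
2^{j(s_c-s(a,b))}\|(P_jw,2^{-j}P_j\pd_tw)\|_{L^aL^b}\lesssim\|w[0]\|_{(j)}+2^{j(s_c+s(\tilde a,\tilde b)-1)}\|P_j\Box w\|_{L^{\tilde a'}L^{\tilde b'}} .
\]
For $j=0$ this follows from the energy and Bernstein inequalities. By \eqref{H} we have $q\geq q_0:=\frac{2(d+1)}{d-1}$, so $(q,q)$ is admissible, and $s(q,q)=s_c$.

From now on we fix $s_0<\frac12$ close to $\frac12$ and put $\sigma=s_c-s_0>0$ and
\[
\frac1a=\frac{(d-1)s_0}{d+1},\qquad\frac1b=\frac12-\frac{2s_0}{d+1},\qquad\frac1{a_*}=\frac1a+\frac1m,\qquad\frac1{b_*}=\frac1b+\frac1m .
\]
Then $(a,b)$ and $(a_*',b_*')$ are admissible, with $s(a,b)=s_0$ and $s(a_*',b_*')=1-s_0$. We also fix $\sigma_1>\sigma$. If $s_c<p+\frac12$, we choose $s_0$ and $\sigma_1$ so that $\sigma_1<p$. Define
\[
\|w\|_j=\sup_{0\leq t\leq1}\|w[t]\|_{(j)}+2^{j\sigma}\|P_jw\|_{L^aL^b}+\|P_jw\|_{L^qL^q}.
\]
If $\Box w=h_1+h_2$, then
\begin{equation}\label{Str}
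\|w\|_j\lesssim\|w[0]\|_{(j)}+2^{j\sigma}\|P_jh_1\|_{L^{a_*}L^{b_*}}+2^{j(s_c-1)}\|P_jh_2\|_{L^1L^2}.
\end{equation}

\begin{lemma}\label{Unique}
Two solutions with the same data agree on the intersection of their (possibly truncated) cones.
\end{lemma}
\begin{proof}
The intersection contains the backward light cone $\Omega$ of each of its points. The difference $u=\psi_1-\psi_2$ belongs to $L^{q_0}(\Omega)$. Suppose that it vanishes up to time $t_0$, and put $\Omega'=\Omega\cap\{t_0<t<t_1\}$. Strichartz's estimate $L^{q_0'}\to L^{q_0}$ and H\"older's inequality give
\[
\|u\|_{L^{q_0}(\Omega')}\lesssim\big\||\psi_1|+|\psi_2|\big\|_{L^q(\Omega')}^{p-1}\|u\|_{L^{q_0}(\Omega')}.
\]
So $u=0$ on $\Omega'$ if $t_1-t_0$ is small, and we iterate.
\end{proof}

\subsection{Frequency envelopes}
We fix a small $\eta=\eta(d,p)>0$ with
\[
4\eta<\omega_0,\qquad2\eta<\min\{\sigma,\ \sigma_1-\sigma,\ \tfrac1{d+1}\}.
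\]
One more smallness condition is imposed in \eqref{LocalLr}. An \emph{envelope} is a positive sequence $(\alpha_j)_{j\geq0}$ with $\alpha_j\leq2^{\eta|i-j|}\alpha_i$. We write $j(\tau)=\lfloor\tau/\log2\rfloor$ and $\alpha(\tau)=\alpha_{j(\tau)}$. For $\mb f\neq0$ the envelope $\alpha_j=\sum_i2^{-\eta|i-j|}\|\mb f\|_{(i)}$ dominates $\|\mb f\|_{(j)}$, and Young's inequality gives
\begin{equation}\label{Env}
\|(2^{j\omega}\alpha_j)_j\|_{\ell^\rho}\lesssim\|\mb f\|_{\FB^{s_c+\omega}_\rho}\qquad(0\leq\omega<\eta).
\end{equation}

\begin{lemma}\label{Pieces}
Let $\mb w_j$ be the rescaled pair of $P_jw$, and let $\mu=2^je^{-\tau}$ with $\tau\geq0$. For every $s\in\RR$ and every ball $B$,
\[
\|\mb w_j(\tau)\|_{\HH^s(B)}\lesssim\mu^{s_p}\|w[t]\|_{(j)}\ \ (\mu\leq1),\qquad
\|\mb w_j(\tau)\|_{\HH^s(\RR^d)}\lesssim\mu^{s-s_c}\|w[t]\|_{(j)}\ \ (\mu>1).
\]
In particular, if $\|w\|_j\leq\alpha_j$ for an envelope $\alpha$, then for $0\leq\omega<\eta$
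\begin{equation}\label{wBounds}
\|\mb w(\tau)\|_{\HH^{s_c-1/2}(\BB_R)}\lesssim\alpha(\tau),\qquad
\|\mb w(\tau)\|_{\FB^{s_c+\omega}_\rho(\BB_R)}\lesssim e^{-\omega\tau}\|(2^{j\omega}\alpha_j)_{j\geq j(\tau)}\|_{\ell^\rho}.
\end{equation}
\end{lemma}
\begin{proof}
If $\mu\leq1$, Bernstein's inequality bounds every derivative of $\mb w_j(\tau)$ uniformly by a constant times $\mu^{s_p}\|w[t]\|_{(j)}$. If $\mu>1$, the Fourier support of $\mb w_j(\tau)$ lies in an annulus of radius comparable to $\mu$, and the bound follows from Plancherel's theorem. For \eqref{wBounds} we sum over $j$, using $\eta<\omega_0$ and the bounded overlap of the annuli.
\end{proof}

\subsection{The free semigroup}
For $s\geq s_c+\frac12$ and $\mb u\in\HH^s(\BB_R)$, extend $\mb u$ to $\RR^d$, solve $\Box u=0$ with these data, and let $\mb S(\tau)\mb u$ be the rescaled pair restricted to $\BB_R$. Since $R\geq1$, the result does not depend on the extension. This defines a strongly continuous semigroup, whose generator we call $\mb L$. Summing the bounds of Lemma~\ref{Pieces} gives
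\begin{equation}\label{FreeDecay}
\|\mb S(\tau)\|_{\HH^s\to\HH^s}\lesssim_{s,\omega}e^{-\omega\tau}\qquad\text{for every }\omega<\omega_0 .
\end{equation}

\section{The linearized wave evolution}
Put $\mb L'_\beta\mb u=(0,pf_\beta^{p-1}u_1)$, and let $\mb S_\beta$ be the semigroup on $\HH$ generated by $\mb L_\beta=\mb L+\mb L'_\beta$. It describes the equation $\Box v=F'(\psi^*_{\beta,1})v$ in the cone. By Duhamel's formula, $\mb S_\beta(\tau)$ is norm continuous in $\beta$, locally uniformly in $\tau$.

We use Lorentz coordinates $(r,y)$ centred at the vertex, with $r=\gamma(\beta)(1-t+\beta\cdot x)$. In the cone $r\simeq\lambda$, and the linearized equation becomes
\begin{equation}\label{Rest}
\pd_r^2v-\Delta_yv=(s_p+1)(s_p+2)r^{-2}v .
\end{equation}
Differentiating the family in its parameters yields the eigenvector $\mb e_\beta=\pd_T\psi^*_{\beta,T}[0]\big|_{T=1}$ of $\mb L_\beta$ with eigenvalue $1$, and the $d$ linearly independent eigenvectors $\pd_{\beta_i}\mb f_\beta$ with eigenvalue $0$.

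\subsection{Spectral decomposition}
\begin{proposition}\label{Spectral}
For $\beta\in K$ there are bounded linear maps $e_\beta^*:\HH\to\RR$, $g_\beta:\HH\to\RR^d$ and $\bPi_\beta:\HH\to\HH$, norm continuous in $\beta$, such that
\[
\mb u=e^*_\beta(\mb u)\,\mb e_\beta+g_\beta(\mb u)\cdot\nabla_\beta\mb f_\beta+\bPi_\beta\mb u
\]
is a decomposition by mutually annihilating projections that commute with $\mb S_\beta$. Moreover, $\|\mb S_\beta(\tau)\bPi_\beta\|\lesssim e^{-\omega_0\tau/2}$ uniformly in $\beta\in K$.
\end{proposition}
\begin{proof}
We complexify. The operator $\mb L'_\beta$ maps $\HH^s(\BB_R)$ to $\HH^{s+1}(\BB_R)$, so it is compact on $\HH$. A compact perturbation does not change the essential growth bound \cite[Proposition IV.2.12]{EN}. By \eqref{FreeDecay}, that of $\mb S_\beta$ is therefore at most $-\omega_0$. Hence the spectrum of $\mb L_\beta$ in $\operatorname{Re}z\geq-\frac34\omega_0$ consists of finitely many eigenvalues of finite algebraic multiplicity, and $\mb S_\beta(\tau)=O(e^{-3\omega_0\tau/4})$ on the complementary spectral subspace \cite[Corollary IV.2.11, Theorem V.3.1]{EN}.

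Let $\mb u\neq0$ satisfy $(z-\mb L_\beta)^J\mb u=0$ for such an eigenvalue $z$. Then $(z-\mb L)\mb u=\mb L'_\beta\mb u+(z-\mb L_\beta)\mb u$. By \eqref{FreeDecay}, $(z-\mb L)^{-1}$ is bounded on every $\HH^s(\BB_R)$ with $s\geq s_c+\frac12$. Induction on $J$ and on the regularity shows that $\mb u$ is smooth up to the boundary. Its orbit is thus a smooth solution $v$ of \eqref{Rest} in $\{|x|\leq R\lambda,\ \lambda>0\}$ with
\[
(r\pd_r+y\cdot\nabla_y+s_p+z)^Jv=0 .
\]
Each derivative $\pd_y^\nu v$ has the same properties with $z$ replaced by $z+|\nu|$. If it is nonzero, then $z+|\nu|$ is an eigenvalue of $\mb L_\beta$, which is impossible for large $|\nu|$. The slices $r=\text{const}$ of the cone are convex, so $v=\sum_{|\nu|\leq D}v_\nu(r)y^\nu$ is a polynomial in $y$, of degree $D$ say.

A nonzero coefficient of top degree solves $v_\nu''=(s_p+1)(s_p+2)r^{-2}v_\nu$, so it is a combination of $r^{-s_p-1}$ and $r^{s_p+2}$. It also satisfies $(r\pd_r+D+s_p+z)^Jv_\nu=0$. Hence $z=1-D$ or $z=-2s_p-2-D$. Since $\operatorname{Re}z>-1$, we get $z=1-D$ and $D\leq1$. Now $\Delta_yv=0$, so all coefficients solve the same ODE. It follows that either $z=1$ and $v$ is a multiple of $r^{-s_p-1}$, or $z=0$ and $v$ is a combination of the functions $r^{-s_p-1}y_i$. The generalized eigenspaces thus have dimensions $1$ and $d$, and are spanned by $\mb e_\beta$ and the $\pd_{\beta_i}\mb f_\beta$.

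The Riesz projections are continuous in $\beta$, being integrals of the resolvent over fixed circles. For each $\beta$ there is $\tau_\beta>0$ with $\|\mb S_\beta(\tau_\beta)\bPi_\beta\|<e^{-\omega_0\tau_\beta/2}$. This inequality persists for nearby parameters, and compactness of $K$ gives the uniform bound.
\end{proof}

\subsection{Waves that move the Lorentz parameter}
Let $\mathcal W$ be the space of real free waves on $\RR^{1,d}$ whose data have smooth Fourier transforms with compact support in $\RR^d\setminus\{0\}$. It is invariant under Lorentz transformations and translations. For $W\in\mathcal W$, the computation of Lemma~\ref{Pieces} applies to all $\tau\in\RR$ and gives
\begin{equation}\label{PacketDecay}
\|\mb L'_\beta\mb W(\tau)\|_\HH\lesssim\|\mb W(\tau)\|_{\HH^{s_c-1/2}(\BB_R)}\lesssim_We^{-\omega_0|\tau|}.
\end{equation}

\begin{lemma}\label{Packets}
There are waves $W_{\beta,i}$, for $\beta\in K$ and $1\leq i\leq d$, lying in a bounded subset of a finite-dimensional subspace of $\mathcal W$, such that
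\[
\int_\RR g_\beta\big(\mb L'_\beta\mb W_{\beta,i}(\tau)\big)\dd\tau
\]
is the $i$-th unit vector of $\RR^d$.
\end{lemma}
\begin{proof}
For a fixed wave the integral is continuous in $\beta$. By compactness and linearity it suffices to find, for each fixed $\beta$, waves $W_1,\dots,W_d\in\mathcal W$ whose integrals form a basis.

Let $h$ be the multiple of $\sqrt r\,Y_{s_p+3/2}(r)$ for which $r^{s_p+1}h(r)\to1$ as $r\to0$, where $Y$ is the Bessel function of the second kind. Then $h''+h=(s_p+1)(s_p+2)r^{-2}h$, and the limit at $0$ may be differentiated with respect to $r\pd_r$. There is a solution of $h_\infty''+h_\infty=0$ such that $h-h_\infty$ and all its derivatives are $O(1/r)$ as $r\to\infty$ \cite[Chapter 10]{NIST}. Fix a nonzero $\zeta\in C_c^\infty(0,\infty)$ with $\zeta\geq0$, and put
\[
v_i(r,y)=\int_{\RR^d}h(r|k|)\,\zeta(|k|)\,k_i\sin(k\cdot y)\dd k .
\]
Define $W_i\in\mathcal W$ by the same formula with $h_\infty$ in place of $h$.

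The function $v_i$ solves \eqref{Rest}, so $g_\beta(\mb v_i(\tau))$ is constant in $\tau$. As $\tau\to\infty$, the pair $\mb v_i(\tau)$ converges smoothly to the eigenvector given by $Cr^{-s_p-1}y_i$, where $C=\int|k|^{-s_p-1}\zeta(|k|)k_1^2\dd k>0$. The vectors $g_\beta(\mb v_i)$ therefore form a basis.

Put $u_i=v_i-W_i$. Then $\pd_\tau\mb u_i=\mb L_\beta\mb u_i+\mb L'_\beta\mb W_i$, and hence $\pd_\tau g_\beta(\mb u_i)=g_\beta(\mb L'_\beta\mb W_i)$. As $\tau\to\infty$ we have $\mb W_i(\tau)\to0$ in $\HH$, so $g_\beta(\mb u_i(\tau))\to g_\beta(\mb v_i)$. It remains to show that $\mb u_i(\tau)\to0$ in $\HH$ along some sequence $\tau\to-\infty$.

By Plancherel's theorem, every spacetime derivative of $u_i$ is $O(1/r)$ in $L^2_y$ as $r\to\infty$. Its square therefore has integral $O(1/\Lambda)$ over the part $\Lambda\leq\lambda\leq2\Lambda$ of the cone. So there are arbitrarily large $\lambda$ for which all derivatives up to order $\lceil s_c\rceil+1$ are $O(1/\lambda)$ in $L^2(|x|<R\lambda)$. For these $\lambda$, scaling gives $\|\mb u_i(\tau)\|_{\HH^k(\BB_R)}\lesssim\lambda^{k-s_c-1}$ for $k=1,\dots,\lceil s_c\rceil+1$. Interpolation yields $\|\mb u_i(\tau)\|_\HH\lesssim\lambda^{-1/2}$.
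\end{proof}

\section{The nonlinear wave evolution}
\subsection{Estimates for the nonlinearity}
Put $G(z)=F(1+z)-1-pz$. For a function $u$ on $\RR^d$ and $M\geq1$, define
\[
[u]_M=\sum_{k\geq0}\min\{1,(2^k/M)^{\sigma_1}\}\|P_ku\|_b,\qquad
\epsilon(u)=\|u\|_q^{p-1}+\mb 1_{\{p>2\}}\|u\|_m .
\]
Uniformly in $M$, the norm $[\,\cdot\,]_M$ is equivalent to the norm of the sum of $B^0_{b,1}$ and $B^{\sigma_1}_{b,1}$, the latter normed by $M^{-\sigma_1}\|\cdot\|$. Multiplication by a function in $C_c^\infty$ is therefore bounded for $[\,\cdot\,]_M$, uniformly in $M$.

\begin{lemma}\label{Chain}
Let $\chi\in C_c^\infty(\RR^d)$ and $M\geq1$. Then $\chi G(u)=g_1+g_2$ with
\[
\|g_1\|_{b_*}+M^{-\sigma_1}\|g_2\|_{B^{\sigma_1}_{b_*,\infty}}\lesssim\epsilon(u)[u]_M .
\]
If $d=2$ and $\chi_0\in C_c^\infty(\RR)$ equals $1$ near $0$, the same holds for $(1-\chi_0)G$ with $\epsilon(u)$ replaced by $\|u\|_q^{p-1}$.
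\end{lemma}
\begin{proof}
If $s_c<p+\frac12$, put $n=\lceil p\rceil-1$ and $\theta=p-n$. Otherwise $p$ is odd, and we take an integer $n>\max\{p,\sigma_1\}$ and $\theta=1$. In both cases $n+\theta>\sigma_1$, and $G^{(n)}$ is H\"older continuous on $\RR$ with exponent $\theta$. For $l\leq n$ we have
\[
|G'(z)|\lesssim|z|^{\min\{1,p-1\}}+|z|^{p-1},\qquad|G^{(l)}(z)|\lesssim1+|z|^{p-l}\ \ (2\leq l\leq p),\qquad G^{(l)}=0\ \ (l>p).
\]
Let $S_M=\sum_{2^k\leq M}P_k$ and $U=S_Mu$. Since $\epsilon(U)\lesssim\epsilon(u)$, H\"older's inequality gives
\begin{equation}\label{Lip}
\|G(u)\|_{b_*}\lesssim\epsilon(u)[u]_1,\qquad\|G(u)-G(U)\|_{b_*}\lesssim\epsilon(u)[u]_M .
\end{equation}
With $\delta_yg=g(\cdot+y)-g$, we have the Jackson inequality
\[
\|(1-S_M)G(U)\|_{b_*}\lesssim\sup_{|y|\leq1/M}M^{-n}\|\delta_y\nabla^nG(U)\|_{b_*}.
\]
Expand $\nabla^nG(U)$ into terms $G^{(l)}(U)\pd^{\nu_1}U\cdots\pd^{\nu_l}U$, and let $\delta_y$ fall on one factor at a time. This bounds $M^{-n}|\delta_y\nabla^nG(U)|$ by finitely many products $\prod_i|D_iU|^{e_i}$. Here $D_i$ is a translate of $M^{-|\nu|}\pd^\nu$, to which we assign the order $\mu_i=|\nu|$, or of $M^{-|\nu|}\delta_y\pd^\nu$, with order $\mu_i=|\nu|+1$. Moreover,
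\[
e:=\sum_ie_i\in[\min\{2,p\},p],\qquad\Sigma:=\sum_ie_i\mu_i\in\{n+\theta,\,n+1\},\qquad\mu_i\leq\Sigma .
\]
Put $Q=(e-1)m>1$, $\vartheta_i=\mu_i/\Sigma$ and $\frac1{r_i}=\frac{\vartheta_i}b+\frac{1-\vartheta_i}Q$. If $\mu_i>0$, Bernstein's and H\"older's inequalities and $\Sigma>\sigma_1$ give
\[
\|D_iU\|_{r_i}\lesssim\sum_{2^k\leq M}\big((2^k/M)^\Sigma\|P_ku\|_b\big)^{\vartheta_i}\|u\|_Q^{1-\vartheta_i}\lesssim[u]_M^{\vartheta_i}\|u\|_Q^{1-\vartheta_i}.
\]
The final bound also holds if $\mu_i=0$. Since $\sum e_i\vartheta_i=1$ and $\sum e_i/r_i=1/b_*$, the product has $L^{b_*}$ norm $\lesssim[u]_M\||u|^{e-1}\|_m\lesssim\epsilon(u)[u]_M$. Together with \eqref{Lip}, this proves
\[
\|(1-S_M)G(u)\|_{b_*}\lesssim\epsilon(u)[u]_M\qquad\text{for all }M\geq1 .
\]
In particular, $\|P_kG(u)\|_{b_*}\lesssim\epsilon(u)[u]_{2^k}\leq(M/2^k)^{\sigma_1}\epsilon(u)[u]_M$ for $2^k\leq M$. So we may take $g_1=\chi(1-S_M)G(u)$ and $g_2=\chi S_MG(u)$.

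If $d=2$, then $s_c<p+\frac12$. The $l$-th derivative of $(1-\chi_0)G$ is $O(|z|^{p-l})$, so only $e=p$ occurs above.
\end{proof}

Fix $\chi\in C_c^\infty(\RR^d)$ with $\chi=1$ on $\BB_R$ and $1+\beta\cdot\xi>0$ on its support for all $\beta\in K$. Fix a bounded linear extension operator $E:H^{s_c+1/2}(\BB_R)\to H^{s_c+1/2}(\RR^d)$. Suppose that we are given a step function $\beta(\tau)\in K$, a piecewise continuous $\bphi(\tau)\in\HH$, and a function $w$ on $[0,1]\times\RR^d$. With $\tilde w(\tau,\xi)=\lambda^{s_p}w(t,\lambda\xi)$, define
\begin{equation}\label{Source}
u=\chi f_\beta^{-1}(E\phi_1+\tilde w),\qquad\mathcal N(t,x)=\lambda^{-s_p-2}\big(\chi f_\beta^pG(u)\big)(\tau,x/\lambda).
\end{equation}
Let $\phi(t,x)=\lambda^{-s_p}\phi_1(\tau,x/\lambda)$. Inside the cone,
\begin{equation}\label{SourceCone}
\mathcal N=F(\psi^*_{\beta,1}+\phi+w)-F(\psi^*_{\beta,1})-F'(\psi^*_{\beta,1})(\phi+w).
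\end{equation}

\begin{proposition}\label{Nonlinear}
Let $\alpha$ be an envelope with $\|\alpha\|_{\ell^2}\leq\delta\leq1$. Suppose that $\|\bphi(\tau)\|_\HH\leq A\alpha(\tau)$ and $\|w\|_j\leq A\alpha_j$. Then the solution of $\Box w'=\mathcal N$, $w'[0]=0$, satisfies
\[
\|w'\|_j\leq C_A\,\delta^{\min\{1,p-1\}}\alpha_j .
\]
\end{proposition}
\begin{proof}
Implicit constants may depend on $A$. Let $\tilde w_i$ be the rescaling of $P_iw$. By Lemma~\ref{Pieces},
\begin{equation}\label{Split}
u=u_0+\chi f_\beta^{-1}\sum_{2^i\lambda>1}\tilde w_i,\qquad\|u_0(\tau)\|_{H^{s_c+1/2}}\lesssim\alpha(\tau).
\end{equation}

\emph{Step 1: the small factor.} We have $H^{s_c+1/2}\subset L^q$, because $\frac d2-\frac dq=s_c+\frac1q$. Also $\|\tilde w\|_{L^q_{\tau,\xi}}=\|w\|_{L^q_{t,x}}\lesssim\|\alpha\|_{\ell^2}$ by the Littlewood--Paley inequality. Thus $\|u\|_{L^q_{\tau,\xi}}\lesssim\delta$.

Let $I=[k\log2,(k+1)\log2]$ and $i>k$. On $I\times\RR^d$, the function $\tilde w_i$ has $L^q$ norm $\lesssim\alpha_i$ and $L^2$ norm $\lesssim2^{-(i-k)s_c}\alpha_i$. Since $u$ is supported in a fixed ball, interpolation and \eqref{Split} give, for $r<q$ and $\eta$ small depending on $r$,
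\begin{equation}\label{LocalLr}
\|u\|_{L^r(I\times\RR^d)}\lesssim\alpha_k .
\end{equation}
We use this only for $r=m$ when $p>2$, and for $r=4$ when $d=2$. If $d\geq3$, then $m\geq2$, and we conclude
\begin{equation}\label{Small}
\|\epsilon(u)\|_{L^m_\tau}\lesssim\delta^{\min\{1,p-1\}} .
\end{equation}

\emph{Step 2: the case $d\geq3$.} Fix $j$, and put $\mu=2^j\lambda$ and $M=\max\{1,\mu\}$. Lemma~\ref{Chain} and scaling give
\[
\|P_j\mathcal N(t)\|_{b_*}\lesssim\lambda^{-1/m}\epsilon(u)\cdot\lambda^{\sigma-1/a}[u]_M ,
\]
where we used $\frac d{b_*}-s_p-2=-\frac1m+\sigma-\frac1a$. By Bernstein's inequality and $\frac12-\frac1a>\frac1{d+1}>2\eta$,
\[
\|P_ku_0\|_b\lesssim2^{-k(\sigma+1/2-1/a)}\alpha(\tau)\leq2^{-k(\sigma+2\eta)}\alpha(\tau).
\]
Hence $[u_0]_M\lesssim M^{-\sigma-2\eta}\alpha(\tau)$. For $2^i\lambda>1$ we have
\[
[\tilde w_i]_M\lesssim\min\{1,2^{(i-j)\sigma_1}\}\lambda^{1/a-\sigma}\|P_iw(t)\|_b .
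\]
Since $\alpha(\tau)\lesssim\max\{\mu,\mu^{-1}\}^\eta\alpha_j$ and $2\eta<\sigma$, it follows that
\[
\lambda^{\sigma-1/a}[u]_M\lesssim2^{-j\sigma}\alpha_j\,\lambda^{-1/a}\min\{\mu,\mu^{-1}\}^\eta+\sum_i\min\{1,2^{(i-j)\sigma_1}\}\|P_iw(t)\|_b .
\]
The right side has $L^a_t$ norm $\lesssim2^{-j\sigma}\alpha_j$, because $\eta<\sigma<\sigma_1-\eta$. Also $\|\lambda^{-1/m}\epsilon(u)\|_{L^m_t}=\|\epsilon(u)\|_{L^m_\tau}$. H\"older's inequality in $t$, \eqref{Small} and \eqref{Str} now give the claim.

\emph{Step 3: the case $d=2$.} Split $G=(1-\chi_0)G+\chi_0G$. Step 2 applies to the first part, since $\|u\|_q^{p-1}$ has $L^m_\tau$ norm $\lesssim\delta^{p-1}$. The second part is $O(z^2)$. The corresponding source $\mathcal N_2$ therefore satisfies $\|\mathcal N_2\|_2\lesssim\lambda^{-s_p-1}\|u\|_4^2$ and $\|\mathcal N_2\|_1\lesssim\lambda^{-s_p}\|u\|_4^2$. Here $s_c-1=-s_p\geq-\frac12$. Bernstein's inequality and \eqref{LocalLr} give
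\[
2^{j(s_c-1)}\|P_j\mathcal N_2\|_{L^1L^2}\lesssim\int_0^\infty\mu^{-s_p}\min\{1,\mu\}\|u\|_4^2\dd\tau\lesssim\sum_k2^{-s_p|j-k|}\alpha_k^2\lesssim\delta\alpha_j ,
\]
and \eqref{Str} finishes the proof.
\end{proof}

\subsection{The modulated evolution}
The next proposition contains both the stability and the instability mechanism. The Lorentz parameter is prescribed during the first $n_0$ steps and evolves freely afterwards.

\begin{proposition}\label{Flow}
There are $L\in\mathbb N$ and $\delta>0$ with the following property. Put $\ell=L\log2$ and $I_n=[n\ell,(n+1)\ell)$. Let $\alpha$ be an envelope with $\|\alpha\|_{\ell^2}\leq\delta$, put $\kappa_n=\alpha_{nL}$, and let $\|\mb f\|_{(j)}\leq\alpha_j$. Let $0\leq n_0\leq\infty$, and let $\beta_{n+1}\in K$ with $|\beta_{n+1}-\beta_n|\leq\kappa_n$ be given for $0\leq n<n_0$. Then there are $T$, a pair $\mb h$, a continuation of $(\beta_n)$ to an infinite sequence in $K$, and $N\in\mathbb N\cup\{\infty\}$ such that:
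\begin{enumerate}[label=(\roman*)]
\item $|T-1|\lesssim\alpha_0$ and $|\beta_{n+1}-\beta_n|\lesssim\kappa_n$. If $N<\infty$, then $N>n_0$ and $\beta_N\in\pd K$.
\item $\|\mb h\|_{(j)}\lesssim\alpha_j$. The pair $\mb h$ is a Schwartz function if $n_0<\infty$, and $\mb h=0$ if $n_0=0$.
\item The solution with data $\mb f_{\beta_0}+\mb f+\mb h$ exists in the part $\tau<N\ell$ of $\Omega_R(T,0)$. For $\tau\in I_n$, $n<N$, and $0\leq\omega<\eta$, its rescaled pair at the vertex $(T,0)$ satisfies
\begin{align}
\|\psi_1(\tau)-f_{\beta_n}\|_{L^2(\BB_R)}&\lesssim\alpha(\tau),\label{Weak}\\
\|\bpsi(\tau)-\mb f_{\beta_n}\|_{\FB^{s_c+\omega}_\rho(\BB_R)}&\lesssim e^{-\omega\tau}\|(2^{j\omega}\alpha_j)_{j\geq j(\tau)}\|_{\ell^\rho}.\label{Strong}
\end{align}
\end{enumerate}
\end{proposition}
\begin{proof}
Rescaling by $T$ moves the vertex to $(1,0)$. It turns $\mb f_{\beta_0}$ into $\psi^*_{\beta_0,1/T}[0]$ and $\mb f$ into $\mb f^T=(T^{s_p}f_1(T\cdot),T^{s_p+1}f_2(T\cdot))$. We have $\|\mb f^T\|_{(j)}\lesssim\alpha_j$ for $T\in[\frac12,2]$. We work in this frame. The constants $L$, $A_1\leq A_2$ and $\delta$ are chosen below, in this order.

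\emph{Step 1: the unknowns.} Let $\mathcal X$ be the set of tuples consisting of a function $w_*$ and sequences $y_n\in\RR$, $\theta_n\in\RR^d$, $\mb z_n\in\HH$, with $\mb z_0=0$ and
\[
\|w_*\|_j\leq\alpha_j,\qquad|y_n|,\ \|\mb z_n\|_\HH\leq A_2\kappa_n,\qquad
|\theta_n|\leq\begin{cases}A_1\kappa_n,&n<n_0,\\ A_2\kappa_n,&n\geq n_0.\end{cases}
\]
We use the topology of $C([0,1],L^2_{\mathrm{loc}})$ for $w_*$, the weak topology for $\mb z_n$, and the product topology on $\mathcal X$. The series $\sum_jP_jw_*$ converges in $L^\infty L^2$ uniformly on $\mathcal X$, and each term is bounded in $L^\infty H^1\cap W^{1,\infty}L^2$. By the Arzel\`a--Ascoli theorem and weak lower semicontinuity of norms, $\mathcal X$ is compact. It is also convex and metrizable.

To a point of $\mathcal X$ we attach the following objects. Put $T=1/(1+y_0)$. For $n<n_0$ put $\hat\beta_{n+1}=\beta_{n+1}$. For $n\geq n_0$ put $\hat\beta_{n+1}=\beta_n+\theta_n$, and let $\beta_{n+1}$ be the point of $K$ nearest to $\hat\beta_{n+1}$. Let $W^n_i$ be the dilate of $W_{\beta_n,i}$ about the vertex whose rescaled pair is $\mb W_{\beta_n,i}(\tau-(n+\frac12)\ell)$. Let $w_{\mb f}$ be the free wave with data $\mb f^T$, and put
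\[
w_\theta=\sum_{n<n_0}\sum_{i=1}^d\theta_n^iW^n_i,\qquad w=w_{\mb f}+w_\theta+w_* .
\]
By scaling and \eqref{Str}, $\|W^n_i\|_j\lesssim1$, and this norm vanishes unless $|j-(n+\frac12)L|\lesssim1$. Hence $\|w\|_j\leq C_LA_1\alpha_j$. Finally, put
\[
\bphi^0=\psi^*_{\beta_0,1+y_0}[0]-\mb f_{\beta_0},\qquad\bphi^n=y_n\mb e_{\beta_n}+\bPi_{\beta_n}\mb z_n\quad(n\geq1).
\]
For $\tau\in I_n$ put $\beta(\tau)=\beta_n$ and
\begin{equation}\label{Phi}
\bphi(\tau)=\mb S_{\beta_n}(\tau-n\ell)\bphi^n+\int_{n\ell}^\tau\mb S_{\beta_n}(\tau-\tau')\mb L'_{\beta_n}\mb w(\tau')\dd\tau'.
\end{equation}
Let $\mb J_n$ be the value of the integral at $\tau=(n+1)\ell$. By \eqref{wBounds},
\begin{equation}\label{PhiBound}
\|\mb J_n\|_\HH\leq C_LA_1\kappa_n,\qquad\|\bphi(\tau)\|_\HH\leq C_LA_2\,\alpha(\tau).
\end{equation}
The jump of $\mb f_\beta+\bphi$ at the end of $I_n$ is measured by
\[
\mb D_n=\mb f_{\beta_n}+\mb S_{\beta_n}(\ell)\bphi^n+\mb J_n-\mb f_{\hat\beta_{n+1}}-\bphi^{n+1}.
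\]

\emph{Step 2: the map.} Let $w_*'$ solve $\Box w_*'=\mathcal N$, $w_*'[0]=0$, with $\mathcal N$ as in \eqref{Source}. Put
\[
\mb z'_{n+1}=\bPi_{\beta_{n+1}}(\mb z_{n+1}+\mb D_n),\qquad y'_n=y_n-e^{-\ell}e^*_{\beta_{n+1}}(\mb D_n),\qquad\theta'_n=\theta_n\mp g_{\beta_{n+1}}(\mb D_n),
\]
with the minus sign for $n<n_0$ and the plus sign for $n\geq n_0$. At a fixed point, all three projections of $\mb D_n$ vanish, so $\mb D_n=0$.

\emph{Step 3: $\mathcal X$ is mapped into itself.} In this step $C$ is independent of $L,A_1,A_2$, and $C_L$ is independent of $A_1,A_2$. We write $o(\kappa_n)$ for terms bounded by $\kappa_n$ times a quantity that tends to $0$ with $\delta$, uniformly in $n$, for fixed $L,A_1,A_2$. Proposition~\ref{Nonlinear} and \eqref{PhiBound} give $\|w_*'\|_j\leq\alpha_j$ for small $\delta$.

We have $|\beta_{n+1}-\beta_n|\leq|\hat\beta_{n+1}-\beta_n|\leq A_2\kappa_n$ and $\bphi^0=y_0\mb e_{\beta_0}+O(y_0^2)$. Taylor's formula and uniform continuity in $\beta\in K$ therefore give, with $\beta=\beta_{n+1}$,
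\[
\mb D_n=(e^\ell y_n-y_{n+1})\mb e_\beta+\bPi_\beta\big(\mb S_\beta(\ell)\mb z_n-\mb z_{n+1}\big)-(\hat\beta_{n+1}-\beta_n)\cdot\nabla_\beta\mb f_\beta+\mb J_n+o(\kappa_n).
\]
Note that $\kappa_k\leq e^{\eta\ell|k-n|}\kappa_n$. Proposition~\ref{Spectral} and \eqref{PhiBound} yield
\begin{align*}
\|\mb z'_{n+1}\|_\HH&\leq\big(Ce^{(\eta-\omega_0/2)\ell}A_2+C_LA_1\big)\kappa_{n+1}+o(\kappa_{n+1}),\\
|y'_n|&\leq\big(e^{(\eta-1)\ell}A_2+C_LA_1\big)\kappa_n+o(\kappa_n),\\
|\theta'_n|&\leq C_LA_1\kappa_n+o(\kappa_n)\qquad(n\geq n_0).
\end{align*}
For $n<n_0$ we use $g_{\beta_n}\mb S_{\beta_n}=g_{\beta_n}$ to get
\[
\theta'_n=\theta_n-\int_{I_n}g_{\beta_n}\big(\mb L'_{\beta_n}\mb w(\tau)\big)\dd\tau+(\beta_{n+1}-\beta_n)+o(\kappa_n).
\]
The part $w_{\mb f}+w_*$ of $w$ contributes at most $C_L\kappa_n$ to the integral. By Lemma~\ref{Packets} and \eqref{PacketDecay}, the $n$-th term of $w_\theta$ contributes $\theta_n$, up to an error of at most $Ce^{-\omega_0\ell/2}A_1\kappa_n$. The $k$-th term, $k\neq n$, contributes at most $Ce^{-\omega_0(|k-n|-1/2)\ell}A_1\kappa_k$. Summing over $k$, we obtain
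\[
|\theta'_n|\leq\big(Ce^{(\eta-\omega_0/2)\ell}A_1+C_L\big)\kappa_n+o(\kappa_n)\qquad(n<n_0).
\]
Choose $L$ so that the exponential prefactors of $A_1$ and $A_2$ are at most $\frac14$. Then choose $A_1\gg C_L$, then $A_2\gg C_LA_1$, and finally $\delta$ small. The new tuple belongs to $\mathcal X$.

\emph{Step 4: continuity.} Consider a convergent sequence in $\mathcal X$. Then $T$ and each $\beta_n,\hat\beta_n$ converge, and $w$ converges in $C([0,1],L^2_{\mathrm{loc}})$. Since $w$ is bounded in $L^\infty H^{s_c}$, the source in \eqref{Phi} converges in $\HH$, locally uniformly in $\tau$. So $\bphi(\tau)$ and $\mb D_n$ converge weakly in $\HH$, and $y_n',\theta_n',\mb z_n'$ converge.

By Rellich's theorem, the function $u(\tau)$ in \eqref{Source} converges in $L^2$ for each $\tau$. Moreover, $u$ is bounded in $L^q_{\tau,\xi}$ with $q>p$ and is supported in a fixed ball. Hence $\mathcal N$ converges in $L^1([0,t_1]\times\RR^d)$ for every $t_1<1$. Each $P_jw_*'$ then converges in $C([0,t_1],L^2)$. By the compactness in Step 1, $w_*'$ converges to the image of the limit.

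\emph{Step 5: conclusion.} The Schauder--Tychonoff theorem gives a fixed point. Let $N$ be the first index with $\hat\beta_N\neq\beta_N$, and $N=\infty$ if there is none. Define $\psi=\psi^*_{\beta_n,1}+\phi+w$ for $\tau\in I_n$, $n<N$. By \eqref{Phi}, $\Box\phi=F'(\psi^*_{\beta_n,1})(\phi+w)$ in this part of the cone. Also $\Box w=\mathcal N$. So \eqref{SourceCone} gives $\Box\psi=F(\psi)$ on each step. Since $\mb D_n=0$, the pair $\bpsi$ is continuous across the steps. Further, $\psi$ belongs to $L^q$ on truncated cones, and
\[
\psi[0]=\psi^*_{\beta_0,1/T}[0]+\mb f^T+w_\theta[0].
\]
We undo the rescaling and define $\mb h$ by $\mb h^T=w_\theta[0]$. Then (i) and (ii) hold by construction, and (iii) follows from \eqref{wBounds} and \eqref{PhiBound}.
\end{proof}

\subsection{Proof of stability in the Besov space}
\begin{proof}[Proof of Theorem~\ref{ThmBesov}]
We may assume $\mb f\neq0$. Apply Proposition~\ref{Flow} with $n_0=0$ and the envelope in \eqref{Env}. Then
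\[
\sum_n|\beta_{n+1}-\beta_n|\lesssim\|\alpha\|_{\ell^1}\lesssim\|\mb f\|_{\FB^{s_c}_1}.
\]
For small $\delta$ the sequence stays away from $\pd K$, so $N=\infty$. It has a limit $\beta^*$, and $|\beta_n-\beta^*|\lesssim\sum_{j\geq j(\tau)}\alpha_j$ for $\tau\in I_n$. The first two assertions follow from \eqref{Strong} with $\omega=0$ and $\rho=1$. For the last one take $\omega=s-s_c$ and $\rho=2$, and note that $\sum_{j\geq j(\tau)}\alpha_j\lesssim e^{-\omega\tau}\|\mb f\|_{\HH^s}$ by \eqref{Env}.
\end{proof}

\subsection{Proof of stability in the Sobolev space}
Let $\alpha$ be the envelope in \eqref{Env}, so that $\|\alpha\|_{\ell^2}\lesssim\|\mb f\|_{\HH^{s_c}}\leq\delta$.

\begin{proof}[Proof of Theorem~\ref{ThmSobolev}(b)]
Apply Proposition~\ref{Flow} with $n_0=0$. The solution is even by Lemma~\ref{Unique}. So \eqref{Weak} gives $\|f_{\beta_n}-f_{-\beta_n}\|_{L^2(\BB_R)}\lesssim\kappa_n$, that is, $|\beta_n|\lesssim\kappa_n$ for $n<N$. By (i), $N=\infty$, and \eqref{Strong} gives the claim.
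\end{proof}

For part (a) we compare different axes. We have $\psi^*_{\beta_0,1}(t,x+\cdot)=\psi^*_{\beta_0,1+\beta_0\cdot x}(t,\cdot)$. For $|x|<\frac14$, a translation and a rescaling by $1+\beta_0\cdot x$ thus let us apply Proposition~\ref{Flow} on the axis through $x$, with $n_0=0$ and envelope $C\alpha$. For each $x$ we fix one outcome: a time $T_x=1+\beta_0\cdot x+O(\alpha_0)$ and a step function $\beta_x(\tau)$. By Lemma~\ref{Unique} the solutions agree where their cones overlap.

For $k\geq1$ let $\beta^k_x$ be the value of $\beta_x$ at the time $t=T_x-2^{-k}$. Then
\begin{equation}\label{Incr}
|\beta^1_x-\beta_0|\lesssim\alpha_0,\qquad|\beta^{k+1}_x-\beta^k_x|\lesssim\alpha_k .
\end{equation}
Fix $\varepsilon_1>0$ such that $K$ contains the ball of radius $3\varepsilon_1$ about $\beta_0$. Let $Q_0$ be a cube centred at $0$ of diameter less than $\frac1{16}$. Call $x\in Q_0$ \emph{$k$-good} if $|\beta^i_x-\beta_0|\leq\varepsilon_1$ for $1\leq i\leq k$.

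\begin{lemma}\label{Compare}
Let $\delta$ be small. If $x$ is $k$-good and $|x'-x|<2^{-k-3}$, then
\begin{equation}\label{Affine}
|\beta^k_{x'}-\beta^k_x|+2^k\big|T_{x'}-T_x-\beta^k_x\cdot(x'-x)\big|\lesssim\alpha_k .
\end{equation}
\end{lemma}
\begin{proof}
We use induction on $k$. By \eqref{Affine} for $k-1$, or by the bound on $T_x$ if $k=1$, we have $|T_{x'}-T_x|\leq2^{-k-2}$. By \eqref{Affine} for the smaller indices, $\beta^i_x$ and $\beta^i_{x'}$ lie within $2\varepsilon_1$ of $\beta_0$ for $i<k$. Part (i) of Proposition~\ref{Flow} then shows that the solution exists in each of the two cones up to time $2^{-k-1}$ before its vertex.

At the time $t=T_x-2^{-k}$, both cone sections contain the ball $x+2^{-k}\BB_{1/2}$. Define
\[
\Psi_{A,\beta}(\xi)=c_p\gamma(\beta)^{-s_p}(A+\beta\cdot\xi)^{-s_p},\qquad
A'=1+2^k\big(T_{x'}-T_x-\beta^k_{x'}\cdot(x'-x)\big)\in[\tfrac58,\tfrac{11}8].
\]
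By \eqref{Weak}, the function $2^{-ks_p}\psi(t,x+2^{-k}\xi)$ lies within $O(\alpha_k)$ of both $\Psi_{1,\beta^k_x}$ and $\Psi_{A',\beta^k_{x'}}$ in $L^2(\BB_{1/2})$. The map $(A,\beta)\mapsto\Psi_{A,\beta}\in L^2(\BB_{1/2})$ is an injective immersion, hence bi-Lipschitz on $[\frac58,\frac{11}8]\times K$. So $|A'-1|+|\beta^k_{x'}-\beta^k_x|\lesssim\alpha_k$. This gives \eqref{Affine}, with a constant that does not depend on the constant in the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmSobolev}(a)]
Let $\overline T$ be the upper semicontinuous envelope of $x\mapsto T_x$. It is bounded and Borel measurable, and the bound for $T_{x'}$ in \eqref{Affine} also holds for $\overline T(x')$. Consider the dyadic subcubes of $Q_0$, counting $Q_0$ as generation $1$. For $x$ in a cube $Q$ of generation $k$, put
\[
M_k(x)=\frac1{|Q|}\int_{\pd Q}\overline T\,\nu\dd S ,
\]
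where $\nu$ is the outer normal. The integrals over interior faces cancel, so $(M_k)$ is a martingale. If $x$ is $k$-good, then \eqref{Affine} and the divergence theorem for affine functions give
\begin{equation}\label{Mart}
|M_k(x)-\beta^k_x|\lesssim\alpha_k .
\end{equation}

Let $C_1\|\alpha\|_{\ell^2}\leq\varepsilon'\leq\varepsilon_1/2$ with $C_1$ large. Let $k^*(x)$ be the first $k$ with $|M_k(x)-\beta_0|>\varepsilon'$. By induction, \eqref{Incr} and \eqref{Mart} show that $x$ is $k$-good for every finite $k\leq k^*(x)$. Hence $|M_1-\beta_0|\leq\varepsilon'/2$, and the $k$-th increment of the stopped martingale is $O(\alpha_k)$.

The Azuma--Hoeffding inequality states that a real martingale with increments bounded by $d_k$ deviates from its initial value by $\varepsilon$ at some time with probability at most $2\exp(-\varepsilon^2/(2\sum d_k^2))$. Applied to each component, it gives
\[
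|\{k^*<\infty\}|\leq C\exp\big(-\varepsilon'^2/(C\|\alpha\|_{\ell^2}^2)\big).
\]
The stopped martingale is bounded, so it converges almost everywhere. Let $Z$ be the union of $\{k^*<\infty\}$ and the null set where convergence fails.

A point $x_0\notin Z$ is $k$-good for all $k$, so $N=\infty$ on its axis. By \eqref{Mart} and \eqref{Incr}, $\beta_{x_0}(\tau)$ converges and stays within $2\varepsilon'$ of $\beta_0$. Now \eqref{Strong} gives the assertion with $\varepsilon=C\varepsilon'$. If $\varepsilon\lesssim\|\mb f\|_{\HH^{s_c}}$, the assertion holds with $Z=Q_0$ once $C$ is large.
\end{proof}

\begin{remark}
In the setting of Theorem~\ref{ThmBesov}, every $x\in Q_0$ is $k$-good for all $k$, and $\beta^k_x$ converges uniformly to a limit $\beta^*(x)$. By \eqref{Affine}, the blowup surface $x\mapsto T_x$ is then $C^1$ and spacelike, with gradient $\beta^*(x)$.
\end{remark}

\subsection{Proof of instability}
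\begin{proof}[Proof of Theorem~\ref{ThmDrift}]
We may assume $1<\rho\leq2$. Choose $K$ so that its interior contains $\beta_0$ and $\beta'$, respectively the closure of the range of $\Gamma$. We apply Proposition~\ref{Flow} with $\mb f=0$. The required perturbation is $\mb h$, which satisfies $\|\mb h\|_{\FB^{s_c}_\rho}+|T-1|\lesssim\|\alpha\|_{\ell^\rho}$.

(a) For large finite $n_0$ put
\[
\beta_n=\beta_0+\tfrac n{n_0}(\beta'-\beta_0)\quad(n\leq n_0),\qquad\alpha_j=\tfrac2{n_0}\,2^{-\eta\max\{j-n_0L,\,0\}}.
\]
Then $\|\alpha\|_{\ell^\rho}\lesssim n_0^{1/\rho-1}$ and $\sum_{n\geq n_0}\kappa_n\lesssim1/n_0$. For large $n_0$ it follows that $N=\infty$ and that $\beta_n$ converges to some $\beta^*=\beta'+O(1/n_0)$. Now apply \eqref{Strong}.

(b) After a linear reparametrization, $\Gamma$ is $1$-Lipschitz. Let $\alpha_j=\delta'/(j+j_0)$ with $1+1/j_0\leq2^\eta$. This is an envelope, its $\ell^\rho$ norm tends to $0$ with $\delta'$, and $\sum_n\kappa_n=\infty$. Let $\varsigma$ be the piecewise linear function with $\varsigma(n\ell)=\sum_{k<n}\kappa_k$. Take $n_0=\infty$ and $\beta_n=\Gamma(\varsigma(n\ell))$. Then $N=\infty$, and $|\Gamma(\varsigma(\tau))-\beta_n|\leq\kappa_n$ for $\tau\in I_n$. The claim follows from \eqref{Strong}.
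\end{proof}

\appendix
\section{Loss of regularity for rough nonlinearities}\label{App}
The following obstruction is in the spirit of known results for the heat and Schr\"odinger equations \cite{CDW,PT}.

\begin{proposition}
Suppose that $p$ is not an odd integer and $s_c\geq p+\frac32$. There is $s>s_c$ such that for all small $\lambda>0$ there is $\mb f$ with $\|\mb f\|_{\HH^s}\lesssim\lambda^{d/2-s}\to0$ for which no solution of \eqref{NLW}, \eqref{Data} satisfies $\psi(\lambda/4)\in H^{s_c}(\BB_{\lambda/2})$.
\end{proposition}
\begin{proof}
We choose $s\in(s_c,\frac d2)$ and construct bounded local solutions $\psi_\lambda$ with two properties. First, the pairs $(\psi_\lambda,\lambda\pd_t\psi_\lambda)(0,\lambda\,\cdot)$ are bounded in $\HH^s(\BB_1)$. Second, $\psi_\lambda(\lambda/4)\notin H^{s_c}(\BB_{\lambda/2})$. Take $\chi\in C_c^\infty(\BB_1)$ equal to $1$ on $\BB_{3/4}$, and put $\mb f=\chi(\cdot/\lambda)(\psi_\lambda[0]-\mb f_{\beta_0})$. The bound on $\mb f$ follows by scaling, and Lemma~\ref{Unique} gives the conclusion.

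Suppose first that $s_c<p+\frac52$, and take $s<p+\frac52$. The problem
\[
pz\Theta''+(p+1)\Theta'=\Theta^p,\qquad\Theta(0)=1,
\]
has an analytic solution near $0$ by the method of majorants, and $\Theta'(0)=\frac1{p+1}$. With $u=\frac{t-x_1}2$ and $v=\frac{t+x_1}2$, the function $\psi_\lambda=u\,\Theta(vF(u))$ solves $\pd_u\pd_v\psi_\lambda=F(\psi_\lambda)$, which is \eqref{NLW}. At $t=0$, both $\psi_\lambda/u$ and $\pd_t\psi_\lambda$ are analytic functions of $|u|^{p+1}$. This gives the first property. For $t>0$ we have $\psi_\lambda=\frac t{p+1}|u|^{p+1}$ modulo $H^{p+3/2}$ near $u=0$. Since $p+1$ is not an even integer, $|u|^{p+1}\notin H^{p+3/2}_{\mathrm{loc}}$. This gives the second property.

Suppose now that $s_c\geq p+\frac52$. Let $U''=F(U)$, $U(0)=0$, $U'(0)=1$. Inverting the energy integral gives $U(r)=r\Phi(|r|^{p+1})$, with $\Phi$ analytic near $0$ and $\Phi'(0)\neq0$. So $U\notin H^{p+5/2}$ near $0$. Put
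\[
\psi_\lambda=U\big(\gamma(\tfrac18)\,(t-\tfrac\lambda4+\tfrac{x_1}8)\big).
\]
On $\{0\}\times\BB_\lambda$ the argument of $U$ is comparable to $-\lambda$, which gives the first property. At $t=\lambda/4$ the argument vanishes on $x_1=0$, which gives the second.
\end{proof}

\end{document}
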